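# The structure of $p$-adic definable groups: split subgroups, connected components and algebraicity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a structure theorem for groups definable with arbitrary parameters in $p$-adically closed fields, and in P-minimal expansions such as the subanalytic one. It describes $G/G^{00}$, determines exactly which compact groups occur as $G^0/G^{00}$, and gives $G^{00}=G^{000}$. We extend the $p$-adic Peterzil–Steinhorn theorem to these expansions. We also prove the conjecture that every $p$-adic Nash group is, up to finite index and finite kernel, an open subgroup of an algebraic group.

## 1. Introduction

Let $F$ be a finite extension of $\mathbb Q_p$, and let $\mathcal F$ be a P-minimal expansion of $F$ with definable Skolem functions. Examples are the pure field and the subanalytic structure $\mathbb Q_{p,\rm an}$ [DD, DHM]. Let $K\succ\mathcal F$ be a monster model, with valuation ring $\mathcal O$ and value group $\Gamma$. A *definable group* lives on a subset of some $K^m$ and may use any parameters from $K$.

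### Previous results

For the pure field, Johnson and Yao [JY] proved the following.

1. A definable group that is not definably compact has a one-dimensional definable subgroup that is not definably compact.
2. $G^0=G^{00}$ if $G$ is defined over $\mathbb Q_p$, or if $G$ is linear.
3. A *definably amenable* group definable in $\mathbb Q_p$ is, up to finite index and finite kernel, an open subgroup of an algebraic group.

Pillay, Yao and Zhang [PYZ] strengthened (1), again for the pure field: there is a dfg subgroup with definable, definably compact coset space. They record (3) without amenability as a longstanding conjecture [PYZ, Conjecture 1.3]. For definable $p$-adic Lie groups, [W] shows that the subgroup generated by the one-parameter subgroups is definable.

With nonstandard parameters, $G^0=G^{00}$ can fail [OP], and [JY, §1] raises the problem of understanding $G/G^{00}$ in general. One-dimensional groups were classified in [Ac1]. Johnson [Jo] proved that in any P-minimal theory *some open subgroup* $H\le G$ has $H/H^{00}$ a $p$-adic Lie group of the expected dimension.

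### New results

Let $P_m$ be the group of nonzero $m$-th powers. We always take $m$ divisible enough that $P_m$ is torsion-free.

- A group is *additive* if it is definably isomorphic to $(K,+)$, and *multiplicative* if it is definably isomorphic to some $P_m$.
- A group is *split* if it has a finite subnormal series of definable subgroups with additive, multiplicative or finite quotients.
- A group is *standard* if it is definably isomorphic to a group $(\mathcal O^d,*)$ with identity $0$ such that $(x,y)\mapsto x*y-x-y$ is $|p^2|$-Lipschitz.
- A *Presburger group* is a group definable with parameters in $(\Gamma,+,<)$.

**Theorem A.** Every definable group $G$ has a split subgroup $B$ and a definably compact subset $W$ such that $G=WB$ and $G/B$ has a definable transversal. If $G$ is not definably compact, it has an additive or multiplicative subgroup.

**Theorem B.** Every definable group $G$ has definable normal subgroups $N\le U$ such that:

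1. $N=N^{000}$, and $N$ contains every definable subgroup $S$ with $S=S^{00}$.
2. $G/N$ is definable, say of dimension $d$, and $U/N$ has a $d$-dimensional standard subgroup of finite index.
3. $G/U$ is definably isomorphic to a Presburger group of dimension $s\le d$.

**Theorem C.** Let $G$ be a definable group, with $U,d,s$ as constructed in Theorem B.

1. $G^{00}=G^{000}$.
2. For some $r\le s$, an open subgroup $\mathcal G$ of $G/G^{00}$ fits into an exact sequence
$$1\to L\to\mathcal G\to(\mathbb R^r\times\widehat{\mathbb Z}^s)/\Lambda\to1.$$
Here $L$ is a torsion-free compact $p$-adic Lie group of dimension $d[F:\mathbb Q_p]$, and $\Lambda\cong\mathbb Z^r$ projects isomorphically onto a lattice of $\mathbb R^r$.
3. The groups $G^0/G^{00}$ with $\dim G=n$ are exactly the compact connected abelian groups that map onto some $(\mathbb R/\mathbb Z)^r$, $r\le n$, with torsion-free profinite kernel.
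4. $G^0=G^{00}$ if and only if $G/U$ has a finite-index subgroup definably isomorphic to $\Gamma^s$. This holds whenever $G$ is defined over $F$.

**Theorem D.** Let $G$ be any group definable in the field $\mathbb Q_p$. Then some definable subgroup of finite index has a definable homomorphism, with finite kernel and open image, to $\mathbf H(\mathbb Q_p)$ for an algebraic group $\mathbf H$.

To my knowledge, Theorems B, C and D are new already for the pure field. Theorem D proves [PYZ, Conjecture 1.3]. The novelty of Theorem A is that it covers expansions. We do not treat general interpretable groups.

Several ideas are borrowed. Producing subgroups from limits along curves is due to Peterzil and Steinhorn [PS]. The reduction through the adjoint representation follows [JY]. Contraction groups and the Prasad–Raghunathan theorem are used in the spirit of [BQ]. The choice of a box of maximal volume in §6 imitates the construction of Néron models, and the quotient $G/U$ is analogous to the $\Gamma$-internal quotients of [HR].

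## 2. Preliminaries

We write $v$ for the valuation and $|\cdot|$ for its multiplicative form, normalized on $F$ as the Haar modulus. Tuples carry the maximum norm. We write $\alpha\lesssim\beta$ if $\alpha\le|p^{-k}|\beta$ for some $k\in\mathbb N$. Put $I=\bigcap_kp^k\mathcal O$, so that $\mathcal O/I\cong\mathcal O_F$. For a model $M$, the definable closure $M\langle a\rangle$ is again a model.

Let $\mathrm{rv}_m:K\to K/(1+p^m\mathcal O)$ be the quotient map. The angular components $\mathrm{ac}_m:K^\times\to(\mathcal O/p^m)^\times$ are definable homomorphisms. So $K^\times/(1+p^m\mathcal O)$ is definably the product of $\Gamma$ and a finite group. We code finite sets and $\infty$ in powers of $\Gamma$.

We use three known facts.

**(F1)** The theory is NIP, $\mathrm{acl}$ has exchange, and uniform finiteness holds. A definable subset of $K^n$ has dimension $n$ exactly when it has interior [HM].

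**(F2)** Over any model $M$, definable subsets of $\Gamma^k$ are Presburger definable over $\Gamma(M)$ [Cl], and definable subsets of $K\times\Gamma^k$ are definable in the pure field [DH; CD, Theorem C]. Hence, by cell decomposition [De], for every $M$-definable $\eta:K\to\Gamma^k$ there are a finite nonempty $C\subset M$ and $m\ge1$ such that $\eta(x)$ depends only on $(\mathrm{rv}_m(x-c))_{c\in C}$. The fibres of this last map are the points of $C$ and the balls $\{y:|y-x|\le|p^m|\min_{c\in C}|x-c|\}$.

**(F3)** A definable function on $K^n$ is strictly differentiable off a set of dimension $<n$ [Jo].

A definable map with zero derivative everywhere has finite image: otherwise, differentiate a Skolem section over a curve in the image.

*Transfer* means proving a first-order statement about a definable family in $\mathcal F$ and concluding it in $K$. For example, the contraction principle holds for definable maps by transfer.

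Pillay's construction [Pi] uses only dimension theory, Skolem functions and (F3). It makes each definable group $G$ a strictly differentiable manifold with finitely many charts $\phi_i:X_i\to G$. As usual, definable subgroups are closed submanifolds, definable homomorphisms are differentiable, and exact sequences give exact sequences of tangent spaces. We write $\mathfrak g=T_1G$.

For $\gamma\ge0$ put
$$W_\gamma=\bigcup_i\phi_i\big(\{x:\ v(x)\ge-\gamma,\ \ x+\{y:v(y)\ge\gamma\}\subseteq X_i\}\big).$$
A set is *bounded* if it lies in some $W_\gamma$. In $\mathcal F$ the $W_\gamma$ form a compact open exhaustion. So, by transfer, $W_\gamma$ is definably compact, and $G$ is definably compact exactly when it is bounded. Likewise, products of bounded sets are bounded, and bounded sets lift to bounded sets along surjective definable homomorphisms.

**Lemma 2.1** (cf. [JY]). After passing to a definable subgroup of finite index, $\ker\mathrm{Ad}=Z(G)$.

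*Proof.* If $\mathrm{Ad}\,g=1$, then $x\mapsto xgx^{-1}$ has zero derivative, so the class of $g$ is finite. Its size is bounded by uniform finiteness. By Baldwin–Saxl, the intersection of the centralizers of all such $g$ has finite index. Pass to this subgroup. ∎

For a small model $M$ defining $G$, let $X(G)=\{x^{-1}y:x,y\in G,\ x\equiv_My\}$. This set is type-definable, and it generates $G^{000}$, the smallest invariant subgroup of bounded index [Si, §8.1]. Surjective definable homomorphisms preserve $X(\cdot)$, $G^{000}$ and $G^{00}$. It follows that the property $G=G^{000}$ is closed under extensions. Additive groups have this property, since $b\equiv_Mb+a$ for all sufficiently large $b$.

## 3. Generic points of $\mathcal O^n$

Whenever we use generic points, we pass to a countable sublanguage that has Skolem functions and defines the data at hand, and $M$ is a countable model. A *large ball* is a set $a+p^k\mathcal O^n\subseteq\mathcal O^n$ with $k\in\mathbb N$. Call $a\in\mathcal O^n$ *generic over $M$* if all points of $a+I^n$ have the same type over $M$.

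**Lemma 3.1.** Every large ball contains a generic point. If $a$ is generic over $M$, then:

1. Each coordinate is generic over the model generated by $M$ and the other coordinates. In particular $\dim(a/M)=n$.
2. $\Gamma(M\langle a\rangle)=\Gamma(M)$, and every $M$-definable map $\mathcal O^n\to\Gamma^k$ is constant on a large ball about $a$.

*Proof.* Let $n=1$. If $a$ is generic, then $a+I$ misses $M$. Conversely, suppose $a+I$ misses $M$. By (F2), every $M$-definable map to $\Gamma^k$ is constant on a large ball about $a$. So $a$ is generic. That ball meets $M$, which gives (2). Such points $a$ exist because a large ball contains uncountably many cosets of $I$.

For general $n$, (1) follows from the definition, and (2) follows by induction and compactness. For existence, let $a$ be generic over $M$ and $b$ generic over $M\langle a\rangle$. Suppose $(a',b')$ is congruent to $(a,b)$ modulo $I$. Choose an automorphism $\sigma$ over $M$ with $\sigma a=a'$. It fixes every large ball, so $\sigma b\in b'+I$. Hence $(a,b)\equiv_M(a',\sigma b)\equiv_M(a',b')$. ∎

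By (2) and the finiteness of $\mathcal O/p^j$, for every $c\in M\langle a\rangle$ and $j\in\mathbb N$,
$$|c-\lambda|\le|p^jc|\quad\text{for some }\lambda\in M.\tag{3.1}$$
In particular $g(a+I^n)\subseteq g(a)(1+I)$ for every $M$-definable function $g$.

**Lemma 3.2.** Let $f:\mathcal O^n\to K$ be $M$-definable and let $a$ be generic over $M$. Then $|Df(a)|\lesssim|f(a)|$, and for all $j\in\mathbb N$ and $x,y\in a+I^n$,
$$|f(x)-f(y)-Df(a)(x-y)|\le|p^j|\,|Df(a)|\,|x-y|.\tag{3.2}$$

*Proof.* First let $n=1$. The function $f$ is strictly differentiable on a large ball $B\ni a$. Put $f_\lambda(x)=f(x)-\lambda x$.

Take any $\lambda\in K$ and any ball $D\subseteq B$, of radius $\epsilon$. By (F2), $f_\lambda(D)$ is partitioned into points and balls by a definable map to a power of $\Gamma$. Apply Lemma 3.1 after rescaling $D$. We obtain a ball $D'\subseteq D$ of radius $|p^k|\epsilon$ such that $f_\lambda(D')$ is a point or lies in a ball contained in $f_\lambda(D)$. By compactness, $k\in\mathbb N$ can be chosen independently of $\lambda$ and $D$.

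If $|f_\lambda'|\le\delta$ on $D$, then every ball in $f_\lambda(D)$ has radius at most $\delta\epsilon$, by comparison of Haar measures and transfer. So $\operatorname{diam}f_\lambda(D')\le\delta\epsilon$.

Now fix $\lambda\in M$. Then $\delta=|f'_\lambda|$ is constant on $a+I$ and lies in $|M|$. Let $R_x$ be the set of $\epsilon$ such that the ball of radius $|p^k|\epsilon$ about $x$ has $f_\lambda$-image of diameter at most $\delta\epsilon$. By (F2) and Lemma 3.1(2), $R_a$ is $M$-definable. Hence $R_x=R_a$ for all $x\in a+I$. We have just shown that every nonzero $\epsilon\in|I|$ lies in some such $R_x$, so it lies in all of them. Thus $f_\lambda$ is $|p^{-k}|\delta$-Lipschitz on $a+I$. Choosing $\lambda$ by (3.1) with $\delta\le|p^{j+k}f'(a)|$ gives (3.2).

For general $n$, change one coordinate at a time. Use Lemma 3.1(1) and the inclusion $\partial_if(a+I^n)\subseteq\partial_if(a)(1+I)$.

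Finally, by compactness, (3.2) with $j=1$ holds on a large ball $a+p^l\mathcal O^n$ on which $|f|$ is constant. Take $x-y=p^le_i$, where $|\partial_if(a)|$ is maximal. This gives $|p^l||Df(a)|\le|f(a)|$. ∎

## 4. Curves and abelian groups

*Eventually* means "for all sufficiently large $t$ in some $P_m$". By (F2), each definable condition on $t$ eventually holds or eventually fails. By compactness, $m$ is uniform in definable families. This defines a complete definable type $\mathbf q$. A *curve* is the germ of a definable function at $\mathbf q$. Bounded curves converge, by transfer.

Roots in a torsion-free $P_m$ are unique, so the germs $t^q$ are defined for $q\in\mathbb Q$. By (F2), a nonzero curve $g$ in $K^n$ eventually satisfies $v(g(t))=qv(t)+\gamma$ for some $q\in\mathbb Q$. Hence $g(t)/t^q$ has a nonzero limit (cf. [Jo]). Put $\deg g=q$ and $\deg0=-\infty$. By compactness, only finitely many degrees occur in a definable family.

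**Lemma 4.1.**

1. $\deg g'\le\deg g-1$, with equality if $\deg g\ne0$. Also $\deg(g(t+s)-g(t))\le\deg g-1$ for each $s\in K$.
2. Let $t\models\mathbf q|M$, and let $u$ be generic over $M\langle t\rangle$. Then $t\models\mathbf q|M\langle u\rangle$, and $\deg D_ug(u,\cdot)\le\deg g(u,\cdot)$ for every $M$-definable $g$.

*Proof.* Part (2) follows from Lemmas 3.1(2) and 3.2.

For (1), let $M$ define $g$ and contain $s$. Choose $m$ so that the asymptotics of the three germs hold along $P_m$. Take $t,u$ as in (2) with $u\in P_m\cap\mathcal O^\times$, and put $t_1=tu$. Lemma 3.2, applied to $u\mapsto g(tu)$, gives
$$|t_1g'(t_1)|\lesssim|g(t_1)|,\qquad|g(t_1+s)-g(t_1)|\le|s||g'(t_1)|.$$
Since $t_1\in P_m$ is larger than every element of $M$, both degree inequalities follow. For the equality, apply the first inequality to $g$ minus its leading term. ∎

For a curve $c$ in a definable group, put $\xi_c(t)=c'(t)c(t)^{-1}\in\mathfrak g$. Its *speed* is $\deg(t\xi_c(t))$.

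**Lemma 4.2.** A curve of negative speed converges.

*Proof.* Suppose $c$ does not converge. Then it eventually leaves every bounded set. Choose a definable $f:G\to K$ with $v(f(g))=-\min\{\gamma:g\in W_\gamma\}$, and a chart $\phi:\mathcal O^n\to G$. Let $M$ define all of this, and take $t,u$ as in Lemma 4.1(2).

Put $h(u,t)=f(\phi(u)c(t))$. Then $\deg h(u,\cdot)>0$. Since $\dim(\phi(u)c(t)/M)=n$, the function $f$ is differentiable at $\phi(u)c(t)$. The chain rule gives
$$t\,\partial_th=D_uh\cdot A(u)\cdot t\xi_c(t),\qquad A(u)=(d\phi_u)^{-1}\circ dL_{\phi(u)},$$
where $L_g$ is left translation. By Lemma 4.1, the left side has degree $\deg h$, and the right side has degree at most $\deg h+\deg(t\xi_c)$. So the speed is nonnegative. ∎

A definable homomorphism from $(K,+)$ to a definable group is injective or trivial. Indeed, a nontrivial kernel is infinite, and then the image is finite and divisible.

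**Lemma 4.3.** Let $A$ be an abelian definable group.

1. If $A$ has a curve of positive speed, it has an additive subgroup.
2. If $A$ is unbounded, it has an additive or multiplicative subgroup.
3. If a definable quotient of $A$ has an additive subgroup, so does $A$.

*Proof.* (1) Reparametrize by a rational power of $t$ so that the speed is $1$. Then $\xi_c\to\xi_0\ne0$. For $u\in K$ put $e_u(t)=c(t+u)-c(t)$. By Lemma 4.1(1), applied to $\xi_c-\xi_0$, the curve $e_u$ has negative speed. So $h(u)=\lim e_u(t)$ exists. The map $h$ is definable, and it is a homomorphism because $e_{u+w}(t)=e_u(t+w)+e_w(t)$.

Suppose $h$ is trivial. Apply Lemma 4.1(2) in a chart at the identity. It gives $\partial_ue_u(t)\to0$ for some $u$. But this derivative, translated to the identity, is $\xi_c(t+u)\to\xi_0$. So $h$ is nontrivial, hence injective.

(2) Skolem functions give an unbounded curve $c$. By (1) and Lemma 4.2 we may assume its speed is $0$, so $t\xi_c(t)\to\xi_0\ne0$ along some $P_m$. For $u\in P_m$ put $e_u(t)=c(ut)-c(t)$. Then
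$$t\xi_{e_u}(t)=ut\,\xi_c(ut)-t\xi_c(t)\to0,$$
so $h(u)=\lim e_u(t)$ exists. Replace $m$ by a multiple so that all these limits hold along $P_m$. Then $h:P_m\to A$ is a homomorphism.

If $h$ had finite image, it would vanish on a large ball in $P_m$. This contradicts Lemma 4.1(2) as before, since $t\xi_c(ut)\to\xi_0/u$. So $\ker h$ is finite, hence trivial.

(3) The identity curve of an additive group has speed $1$. Any definable lift has speed at least $1$, so (1) applies. ∎

**Lemma 4.4.** The orbits of a free definable action of a split group on a definable set have a definable transversal.

*Proof.* Finite sets of tuples are coded in the field, which handles finite groups. By induction along the series, we may assume the group is $K$ or $P_m$.

Let $M$ define the action and let $X$ be an orbit. Put $M_X=K\cap\mathrm{dcl}^{\rm eq}(M,\ulcorner X\urcorner)$, which is a model. By compactness it suffices to show that $X$ has a point in $M_X$.

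Fix $y\in X$ and a coordinate $i$ for which the germ $(y\cdot t)_i$ is nonconstant. Let $\ell\in K\cup\{\infty\}$ be its limit. The limit is unchanged when $y$ is moved by $K$, or by a suitable $P_{m'}$ in the multiplicative case. So it takes finitely many values as $y$ ranges over $X$, and $\ell\in M_X\cup\{\infty\}$.

Thus one of $f=x_i$ and $f=1/(x_i-\ell)$ is $M_X$-definable and unbounded on $X$. Only finitely many fibres of $f|_X$ are infinite. So for some $\lambda\in M^\times$, the set $X\cap f^{-1}(\lambda t)$ is eventually finite and nonempty. Selecting a point from it gives a curve $\sigma$ in $X$ definable over $M\ulcorner X\urcorner$.

Place $\sigma$ in an $M$-definable family $(\sigma_b)$ of curves, each contained in one orbit. Choose $b$ in $M_X$ minimizing $\deg(\sigma-\sigma_b)$. Suppose the difference is nonzero, with leading term $\mu t^q$. Then $\mu$ lies in $M_X$. The $M_X$-definable condition
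$$(\sigma_{b'}-\sigma_b)/t^q\to\mu$$
has a solution $b'$, hence a solution in $M_X$. This contradicts minimality. So $\sigma=\sigma_b$. Therefore $X$ is $M_X$-definable and has a point in $M_X$. ∎

## 5. The adjoint representation and Theorem A

Throughout, $\mathbf S$ denotes a simply connected, almost $F$-simple, $F$-isotropic algebraic group. We use the following classical results.

- **(S1)** $\mathbf S(F)$ is generated by its one-parameter unipotent subgroups [PlR, §7.2]. Its proper open subgroups are compact [Pr].
- **(S2)** $\mathbf S(F)$ has a universal topological central extension $\widetilde S$, which is perfect and has finite kernel [PrR].
- **(S3)** $\mathbf S(F)=\Omega\,\mathbf A(F)\mathbf U(F)$, where $\Omega$ is compact, $\mathbf A$ is a maximal split torus, and $\mathbf U$ is the unipotent radical of a minimal parabolic containing $\mathbf A$ [PlR, Theorem 3.1].
- **(S4)** There are finitely many $\mathbf S$ of each dimension, and the image of $\mathbf S(F)$ in $\mathrm{Aut}_F(\mathrm{Lie}\,\mathbf S)$ has finite index. Both follow from finiteness of Galois cohomology [PlR, §6.4].

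It follows that *$\mathbf S(F)$ is a finite product of one-parameter unipotent subgroups*. Indeed, some such product is a neighbourhood of $1$, so by (S1) every compact set lies in such a product. So does $\mathbf U(F)$. So does a finite-index subgroup of $\mathbf A(F)$, since $\mathbf A$ is generated by the diagonal tori of finitely many homomorphisms $\mathrm{SL}_2\to\mathbf S$ [BT, §7]. Now apply (S3).

Unipotent elements are commutators, by Jacobson–Morozov. Hence $\mathbf S(F)$ and $\widetilde S$ have finite commutator width.

We also use two standard observations.

**(T)** If a subgroup of $\mathrm{GL}_n(F)$ acts semisimply and all its eigenvalues have absolute value $1$, it is relatively compact. Indeed, its traces are integral, and the trace form on its linear span is nondegenerate.

**(E)** Let $H\le\mathrm{GL}_n(F)$ be definable, $h\in H$ and $X\in\mathrm{Lie}\,H$. If $h^kXh^{-k}\to0$, then $X$ is nilpotent and $\exp(FX)\subseteq H$. Indeed, $\exp$ maps a neighbourhood of $0$ in $\mathrm{Lie}\,H$ into $H$, and we can conjugate by powers of $h$.

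In the next two lemmas, $\ker\mathrm{Ad}=Z(G)=Z$ and $H=\mathrm{Ad}(G)\le\mathrm{GL}_n(K)$.

**Lemma 5.1.** One of the following holds.

1. $H$ is bounded.
2. $H$ has a normal subgroup $\exp\mathfrak w$, where $\mathfrak w\neq0$ is a vector space of commuting nilpotent matrices.
3. In a suitable basis, $H$ contains $S=\rho(\mathbf S(K))$ for some $\mathbf S$ and some nontrivial $F$-representation $\rho$, and $S\,C_H(S)$ has finite index in $H$.

*Proof.* For fixed $n$ there are finitely many pairs $(\mathbf S,\rho)$ up to isomorphism, and we shall bound the index in (3) in terms of $n$. So by transfer we may work in $\mathcal F$.

Let $\mathbf L$ be the identity component of the Zariski closure of $H$. Let $\mathfrak l$ be its Lie algebra and $\mathbf R$ its unipotent radical. Then $\mathfrak h=\mathrm{Lie}\,H$ is an ideal of $\mathfrak l$. The action of $H$ on $\mathfrak l/\mathfrak h$ therefore has zero derivative, hence finite image. So for $h\in H$ the space
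$$\mathfrak u_h=\{X\in\mathfrak l:h^kXh^{-k}\to0\}$$
lies in $\mathfrak h$, and $\exp\mathfrak u_h\subseteq H$ by (E).

*Case 1: $H\cap\mathbf R(F)$ is not compact.* Its logarithm is closed, unbounded and stable under $\mathbb Z_p$. Rescaling an unbounded sequence and taking a limit shows that it contains a line $\mathbb Q_pX$. An unbounded definable subgroup of $F$ is all of $F$: for some $\lambda\neq0$ and every $s$, it eventually contains both $\lambda t$ and $\lambda(t+s)$. So $\exp(FX)\subseteq H$.

Let $\mathfrak v$ be the Lie algebra generated by all $X\in\mathrm{Lie}\,\mathbf R$ with $\exp(FX)\subseteq H$. The subgroup $H\cap\exp\mathfrak v$ surjects onto the abelianization of the nilpotent group $\exp\mathfrak v$, so it equals $\exp\mathfrak v$. The centre of $\mathfrak v$ gives (2).

*Case 2: $H\cap\mathbf R(F)$ is compact and every $\mathfrak u_h$ is zero.* All eigenvalues of $H$ on $\mathfrak h\cong\mathfrak g/T_1Z$ are then units, and hence so are those on $\mathfrak g$. By (T), the image of $H$ acting on the semisimplification of $\mathfrak g$ is compact. The kernel is a normal unipotent subgroup, so it lies in $H\cap\mathbf R(F)$. This gives (1).

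*Case 3: $H\cap\mathbf R(F)$ is compact and some $\mathfrak u_h\ne0$.* Replace $h$ by a power lying in $\mathbf L(F)$. By (E), $\mathfrak u_h$ and $\mathfrak u_{h^{-1}}$ meet $\mathrm{Lie}\,\mathbf R$ trivially. Let $\mathfrak r$ be the solvable radical of $\mathfrak l$. Since $\mathbf L$ acts trivially on $\mathfrak r/\mathrm{Lie}\,\mathbf R$, the eigenvalues of $h$ on $\mathfrak r$ are units. Hence
$$[\mathfrak u_h,\mathfrak r]\subseteq\mathfrak u_h\cap\mathfrak r=0.$$

The centralizer $\mathfrak c$ of $\mathfrak r$ is an ideal whose radical $\mathfrak c\cap\mathfrak r$ is central in it. So $\mathfrak c$ is the direct sum of $\mathfrak c\cap\mathfrak r$ and some simple ideals of $\mathfrak l$. One of these, say $\mathfrak s$, meets $\mathfrak u_h$ nontrivially. Then $\mathfrak s\subseteq\mathfrak h$, since $\mathfrak h$ is an ideal.

Let $\rho:\mathbf S\to\mathbf L$ integrate $\mathfrak s$, with $\mathbf S$ simply connected. Then $\rho^{-1}(H)$ is open and noncompact in $\mathbf S(F)$. So $\mathbf S$ is isotropic, and $\rho^{-1}(H)=\mathbf S(F)$ by (S1). The stabilizer of $\mathfrak s$ in $H$ has index at most $n^2$. Now (S4) gives (3), with a bound on the index. ∎

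**Lemma 5.2.** Suppose $H$ contains $S=\rho(\mathbf S(K))$ with $\rho$ nontrivial. Put $E=\mathrm{Ad}^{-1}(S)$ and $Q=[E,E]$. Then $Q$ is definable and perfect, $\mathrm{Ad}(Q)=S$, $Q\cap Z$ is finite, and $Q=Q^{000}$.

*Proof.* In $\mathcal F$, pull $E$ back to a central extension of $\mathbf S(F)$. By (S2), $\rho$ lifts to a homomorphism $\widetilde S\to E$. Its image is perfect and, together with $Z$, generates $E$. So the image is $[E,E]$. This bounds both $|Q\cap Z|$ and the commutator width in terms of $(\mathbf S,\rho)$. The first four assertions therefore transfer to $K$.

Also by transfer, $S$ is generated by additive subgroups, so $S=S^{000}$. Hence $Q=Q^{000}(Q\cap Z)$. Taking commutator subgroups gives $Q=Q^{000}$. ∎

**Proposition 5.3.** After passing to a definable subgroup of finite index, every definable group $G$ satisfies one of the following.

- **(a)** $G$ has a normal subgroup $V$ definably isomorphic to $K^k$, with $k\ge1$.
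- **(b)** $G=QC$, where $Q$ is as in Lemma 5.2, $C$ is a definable subgroup centralizing $Q$, and $Q\cap C$ is finite.
- **(c)** $G=WZ$, where $W$ is bounded and $Z$ is a central definable subgroup with no additive subgroup.

*Proof.* First we note that the additive subgroups of an abelian definable group $E$ generate a copy of some $K^k$. Let $V$ be a maximal direct sum of them. Then $E/V$ is definable by Lemma 4.4. Any additive subgroup maps non-injectively, hence trivially, to $E/V$.

So (a) holds if some abelian normal definable subgroup has an additive subgroup. Pass to the subgroup of Lemma 2.1, and assume this does not happen. Then every definable homomorphism $K^k\to Z$ is trivial. Apply Lemma 5.1.

Alternative (1) gives (c).

In alternative (2), the commutator of $E=\mathrm{Ad}^{-1}(\exp\mathfrak w)$ induces a biadditive map $\mathfrak w\times\mathfrak w\to Z$, which must be trivial. So $E$ is abelian and normal. It has an additive subgroup by Lemma 4.3(3), contrary to assumption.

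In alternative (3), put $C=\mathrm{Ad}^{-1}(C_H(S))$. For $x\in C$, the map $[x,\cdot]:Q\to Z$ is a homomorphism, and it is trivial because $Q$ is perfect. The group $Q\cap C$ is finite because $S$ has finite centre. Since $QC$ has finite index, we get (b). ∎

**Proof of Theorem A.** The transversal comes from Lemma 4.4. We construct $B$ by induction on dimension, and may pass to finite-index subgroups.

In case (a), pull back a subgroup from $G/V$. In case (c), take $B=1$ if $Z$ is bounded. Otherwise $Z$ has a multiplicative subgroup $T$ by Lemma 4.3, and we pull back from $G/T$.

In case (b), write $\mathbf A(K)=(K^\times)^k$. Let $B_Q$ be the preimage in $Q$ of $\rho(P_m^k\ltimes\mathbf U(K))$. It is split, because $\rho$ is injective on this torsion-free group. By (S3), $Q=W_QB_Q$ with $W_Q$ bounded. By induction, $C=W_CB_C$. Then $B=B_QB_C$ is split, and $G=W_QW_CB$.

Now let $G$ be unbounded. In cases (a) and (c) we have already found an additive or multiplicative subgroup. In case (b), take the preimage in $Q$ of an additive subgroup of $S$. Its commutator induces a biadditive map from $K\times K$ to a finite group, so it is abelian. Apply Lemma 4.3(3). ∎

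## 6. Proof of Theorem B

### Standard groups

For a standard group $U_0=(\mathcal O^n,*)$, put $U_j=p^j\mathcal O^n$ and $U_\infty=I^n$.

**Lemma 6.1.** Every ball about $0$ is a normal subgroup of $U_0$, and its cosets are its additive cosets. Moreover $U_\infty\subseteq X(U_0)$, and $U_0/U_\infty$ is a torsion-free compact $p$-adic Lie group of dimension $n[F:\mathbb Q_p]$. Every nontrivial definable subgroup of $U_0$ has a proper definable subgroup of finite index.

*Proof.* Left and right translations are bijective isometries, which gives the first assertion.

Let $g\in U_\infty$. Given finitely many formulas, a generic $x$ satisfies the same ones as $x*g\in x+I^n$. So $g\in X(U_0)$ by compactness.

The induced law on $U_0/U_\infty=\mathcal O_F^n$ satisfies the same Lipschitz condition. By induction on $k$, the map $x^{*k}-kx$ is $|p^2|$-Lipschitz. So the $p$-th power map is a bijection $p^j\mathcal O_F^n\to p^{j+1}\mathcal O_F^n$ for each $j$. Also, commutators lie in $p^2\mathcal O_F^n$. Thus the quotient is a uniform pro-$p$ group of dimension $n[F:\mathbb Q_p]$. Such a group is torsion-free and $p$-adic analytic [DDMS, Chapters 4 and 8].

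For the last assertion, let $\epsilon$ be the largest norm of an element of the subgroup, and intersect the subgroup with $\{x:|x|<\epsilon\}$. ∎

### Boxes

Let $\dim G=n$ and fix a basis of $\mathfrak g$. For a map $\psi$ from a subset of $K^n$ to $G$, let $J_\psi$ be the absolute value of the determinant of its derivative, left-translated to $\mathfrak g$.

A *box* is the image of a definable injection $\psi:\mathcal O^n\to G$ with $J_\psi$ constant off a set of dimension $<n$. This constant is the *volume* of the box. In $\mathcal F$ it is the left Haar measure, so by transfer it does not depend on $\psi$.

A *box decomposition* is a definable map $\chi:G\to\Gamma^n\times\{1,\dots,l\}$ whose $n$-dimensional fibres are boxes. By compactness, the volume of these boxes is a definable function.

**Lemma 6.2.** Every definable group has a box decomposition.

*Proof.* We claim that for each definable $\eta:K^n\to\Gamma^k$ there are $m$ and a finite definable partition of $K^n$ into sets $\theta(Y)$ such that:

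- $\theta$ is a definable bijection of the form $\theta(y)_i=y_i+c_i(y_1,\dots,y_{i-1})$;
- $Y$ and $\eta\circ\theta|_Y$ are invariant under coordinatewise multiplication by $(1+p^m\mathcal O)^n$.

Write $x=(x',x_n)$. By compactness and Skolem functions, (F2) holds for $\eta(x',\cdot)$ with a uniform $m$ and finitely many definable centres $c_j(x')$. Partition according to the first nearest centre. On the $j$-th piece put $y_n=x_n-c_j(x')$. Membership in this piece, and the value of $\eta$ on it, depend only on $x'$ and $\mathrm{rv}_m(y_n)$.

For each $x'$, this dependence is described by a Presburger set. By (F2) and compactness, that set is determined by a definable tuple $\eta_j(x')$ in $\Gamma$. Applying the induction hypothesis to $(\eta_j)_j$ proves the claim.

Now make the images of the charts $\phi_i$ disjoint by shrinking their domains. Apply the claim to a function recording the new domain and $J_{\phi_i}$. Each $\theta$ has Jacobian determinant $1$ wherever it is differentiable. So the orbits of $(1+p^m\mathcal O)^n$ in $Y\cap(K^\times)^n$ map to boxes. These orbits are indexed by $\Gamma^n$ times a finite set, and the remainder has dimension $<n$. ∎

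Say that $G$ has *bounded volume* if $|\det\mathrm{Ad}|=1$ on $G$ and the volumes in some box decomposition are bounded above. This property passes from a finite-index subgroup to $G$, by translating the decomposition.

**Lemma 6.3.** A group satisfying Proposition 5.3(c) has bounded volume.

*Proof.* The image of $v\circ\det\mathrm{Ad}$ is a bounded definable subgroup of $\Gamma$, so it is trivial. If $Z$ is bounded, so is $G$. Then the volumes are bounded by transfer, since compact groups have finite Haar measure.

Otherwise $Z$ has a multiplicative subgroup $T$. By Lemmas 4.4 and 4.3(3), $G/T$ is definable and satisfies (c). By induction it has a decomposition with bounded volumes. Choose a definable section $\sigma:G/T\to G$ and $k$ with $1+p^k\mathcal O\subseteq T$. Decompose $G$ into the sets
$$\sigma(B)\cdot t(1+p^k\mathcal O),$$
where $B$ is a fibre in $G/T$ and $t\in T$. When $B$ is a box, the product parametrization has block triangular derivative. So the product is a box whose volume is a fixed multiple of that of $B$. ∎

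**Proposition 6.4.** Let $G$ have bounded volume and dimension $n$. Then $G$ has an $n$-dimensional standard subgroup $U_0$ with the following property. For every $j$, the normal core $U^{(j)}$ of $U_j$ contains some $U_k$, and $G/U^{(j)}$ is definably isomorphic to a Presburger group of dimension at most $n$.

*Proof.* Fix a decomposition $\chi$ with bounded volumes. By (F2) there is a largest volume $\lambda$. Let $\phi$ parametrize a box of that volume, and let $M$ define these data.

*Step 1: the standard subgroup.* Let $(a,b)\in\mathcal O^{2n}$ be generic over $M$. By Lemma 3.1, for $(x,y)$ in a large ball about $(a,b)$, the products $\phi(x)\phi(y)$ lie in a single $M$-definable fibre of $\chi$. This fibre has dimension $n$. So it is a box, with an $M$-definable parametrization $\psi$ and volume $\lambda'\le\lambda$. Put
$$f(x,y)=\psi^{-1}(\phi(x)\phi(y)),\qquad c=f(a,b),$$
and let $A=D_xf(a,b)$ and $B=D_yf(a,b)$.

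Since $\dim(c/M)=n$ and $|\det\mathrm{Ad}|=1$, the chain rule gives
$$|\det A|=|\det B|=\lambda/\lambda'\ge1.$$
Lemma 3.2 gives $|A|,|B|\lesssim1$. Hence $|A^{-1}|,|B^{-1}|\lesssim1$ and $\lambda\lesssim\lambda'$. The same lemma shows that $f(x,y)-Ax-By$ is $|p^j|$-Lipschitz on $(a,b)+I^{2n}$ for every $j$.

By compactness each of these estimates holds on a large ball. The contraction principle then shows that
$$x\mapsto z=f(x,b)-c,\qquad y\mapsto w=f(a,y)-c$$
are bijections from $a+I^n$ and $b+I^n$ onto $I^n$. Their inverses have Lipschitz constants $\lesssim1$.

Put $e(z)=\phi(a)^{-1}\psi(c+z)\phi(b)^{-1}$. Then $e(z)=\phi(a)^{-1}\phi(x)$ and $e(w)=\phi(y)\phi(b)^{-1}$. Therefore
$$z*w:=e^{-1}(e(z)e(w))=f(x,y)-c.$$
So $z*w-z-w$ is $|p^2|$-Lipschitz on $I^{2n}$. By compactness, $*$ is defined and has this property on some $p^k\mathcal O^{2n}$. As $0*0=0$, the ball $p^k\mathcal O^n$ is closed under $*$. It contains inverses by the contraction principle.

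After rescaling, $U_0=e(p^k\mathcal O^n)$ is a standard subgroup. Every left coset of every $U_j$ is a box of volume $\gtrsim\lambda$.

*Step 2: $G/U_j$ is a Presburger set.* By Lemma 3.1 and compactness, there is $k\ge j$ such that each left coset of $U_j$ contains a left coset of $U_k$ on which $\chi$ is constant. By comparison of volumes and transfer, a fibre of $\chi$ contains only a bounded finite number of cosets of $U_k$.

For $\gamma\in\Gamma^n$, let $Y_\gamma\subseteq G/U_j$ consist of the cosets containing a $U_k$-coset that lies in some $\chi^{-1}(\gamma,i)$. The sets $Y_\gamma$ cover $G/U_j$, and their sizes are at most some $h\in\mathbb N$.

Skolem functions give a definable map $b\mapsto y(b)\in(G/U_j)^h$ that lists $Y_{v(b)}$ whenever this set is nonempty. Here $b\in(K^\times)^n$ and $v$ is taken coordinatewise. On each $v^{-1}(\gamma)$ the map $y$ takes finitely many values. By Lemma 3.1 and compactness, it is constant on some orbit of $(1+p^m\mathcal O)^n$ in $v^{-1}(\gamma)$, with $m$ independent of $\gamma$.

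Thus $G/U_j$ is the image of a definable subset of
$$(K^\times/(1+p^m\mathcal O))^n\times\{1,\dots,h\}.$$
By (F2) and definable choice in Presburger arithmetic, $G/U_j$ is in definable bijection with a Presburger set of dimension at most $n$.

*Step 3: normal cores.* For $x\in G/U_j$, the orbit map $u\mapsto ux$ on $U_0$ can now be viewed as a definable map to a power of $\Gamma$. By Lemma 3.1 it is constant on a coset of some $U_k$. So $U_k$ fixes $x$. By compactness one $k$ works for all $x$, which means $U_k\subseteq U^{(j)}$. Finally, $G/U^{(j)}$ is a definable quotient of the Presburger set $G/U_k$. ∎

### Presburger groups

For $a\in\Gamma$ with $a>\mathbb Z$, put $O(a)=\bigcup_{k\in\mathbb N}[-ka,ka]$. The map $x\mapsto\mathrm{st}(x/a)$ sends $O(a)$ onto $\mathbb R$.

**Fact 6.5** (Acosta López [Ac2], extending Onshuus–Vicaría [OV]). Every Presburger group $\Pi$ has a finite-index definable subgroup definably isomorphic to
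$$\Pi_1=\big(\Gamma^{s-r}\times O(a_1)\times\dots\times O(a_r)\big)/\Lambda,$$
where $\Lambda\cong\mathbb Z^r$ maps isomorphically onto a lattice in $\mathbb R^r$. Here $s=\dim\Pi$. Every such quotient is a definable group, by means of a definable fundamental domain.

**Lemma 6.6.** The group $\Pi^{00}$ is torsion-free and is contained in $X(\Pi)^s$, the set of products of $s$ elements of $X(\Pi)$. Moreover $\Pi_1/\Pi^{00}\cong(\mathbb R^r\times\widehat{\mathbb Z}^s)/\Lambda$.

*Proof.* Standard parts and residues give a map $\Gamma^{s-r}\times\prod O(a_i)\to\mathbb R^r\times\widehat{\mathbb Z}^s$. It is surjective by saturation and continuous for the logic topology. Its kernel $D$ is type-definable and torsion-free. It embeds in $\Pi_1$ with bounded index, so $\Pi^{00}\subseteq D$.

Let $\delta$ be a coordinate of an element of $D$. It is divisible, and if it belongs to the factor $O(a_i)$ it is infinitesimal relative to $a_i$. Given finitely many Presburger subsets of $\Gamma$, there is $x$ in $\Gamma$, respectively in $[0,a_i]$, such that $x$ and $x+\delta$ belong to the same ones: take $x$ far from their finitely many endpoints. By compactness, $D\subseteq X(\Pi)^s\subseteq\Pi^{00}$. ∎

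**Proof of Theorem B.** We claim that some finite-index definable subgroup $G_1$ has a normal definable subgroup $N=N^{000}$ such that $G_1/N$ is definable and has bounded volume.

Use induction on dimension and Proposition 5.3. In case (c), take $N=1$ and use Lemma 6.3. In cases (a) and (b), the groups $G/V$ and $G/Q\cong C/(C\cap Q)$ are definable by Lemma 4.4. Apply the induction hypothesis to them and pull back, using $V=V^{000}$ and $Q=Q^{000}$. This proves the claim.

Let $S=S^{00}$ be a definable subgroup of $G$. Then $S\le G_1$. Apply Proposition 6.4 to $G_1/N$. By Lemma 6.6, no nontrivial Presburger group equals its own $00$-component. So the image of $S$ lies in $U^{(0)}$, and it is then trivial by Lemma 6.1. Thus $S\le N$.

This characterizes $N$, so $N$ is normal in $G$. The group $G/N$ is definable and has bounded volume. Apply Proposition 6.4 to $G/N$, and let $U$ be the preimage of $U^{(0)}$. ∎

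## 7. Proof of Theorem C

Since $N\subseteq G^{000}$, we may assume $N=1$. Use the subgroups of Proposition 6.4, so that $U=U^{(0)}$ and $\bigcap_jU^{(j)}=U_\infty$. Put $\Pi^{(j)}=G/U^{(j)}$ and $\Pi=\Pi^{(0)}$. Work over a small model defining all these data.

**(1)** Let $g\in G^{00}$. Its image in $\Pi^{(j)}$ lies in $X(\Pi^{(j)})^d$ by Lemma 6.6. So $g\in X(G)^dU^{(j)}$ for every $j$. By compactness and Lemma 6.1,
$$g\in X(G)^dU_\infty\subseteq X(G)^{d+1}\subseteq G^{000}.$$

**(2)** The surjection $G/G^{00}\to\Pi/\Pi^{00}$ has kernel $U/(U\cap G^{00})$. We know that $U_\infty\subseteq G^{00}$. Conversely, the image of $U\cap G^{00}$ in $\Pi^{(j)}$ is a finite subgroup of the torsion-free group $(\Pi^{(j)})^{00}$, so it is trivial. Hence $U\cap G^{00}=U_\infty$.

Take $L=U/U_\infty$, and let $\mathcal G$ be the preimage of $\Pi_1/\Pi^{00}$. Lemmas 6.1 and 6.6 give the exact sequence.

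**(3)** The group $C=G^0/G^{00}$ is the identity component of $\mathcal G$. By (2), $\mathcal G$ maps onto $(\mathbb R/\mathbb Z)^r$. The kernel is an extension of $\widehat{\mathbb Z}^s$ by $L$, so it is torsion-free and profinite. A surjection of compact groups is surjective on identity components, so $C$ maps onto the torus. The commutator map sends the connected space $C\times C$ into the profinite kernel. So $C$ is abelian and has the stated form.

Conversely, let $0\to D\to C\to(\mathbb R/\mathbb Z)^r\to0$ be as in the statement. The dual of $C$ lies between $\mathbb Z^r$ and $\mathbb Q^r$. So the covering map of the torus lifts to $\varphi:\mathbb R^r\to C$, with dense image. Then $\varphi(\mathbb Z^r)$ is dense in $D$, and
$$C\cong(\mathbb R^r\times D)/\{(k,-\varphi(k)):k\in\mathbb Z^r\}.$$
Being a torsion-free quotient of $\widehat{\mathbb Z}^r$, the group $D$ is $\prod_\ell\mathbb Z_\ell^{r_\ell}$ with all $r_\ell\le r$. Embed it in $\widehat{\mathbb Z}^r$.

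Fix $a>\mathbb Z$ in $\Gamma$. Choose $\lambda_i\in O(a)^r$ with image $(e_i,-\varphi(e_i))\in\mathbb R^r\times\widehat{\mathbb Z}^r$, and put $\Pi'=O(a)^r/\langle\lambda_1,\dots,\lambda_r\rangle$. By Lemma 6.6, $\Pi'/\Pi'^{00}$ contains $C$ with profinite quotient $\widehat{\mathbb Z}^r/D$. So $C$ is its identity component.

By saturation, choose $q_i\in(K^\times)^r$ with coordinatewise valuation $\lambda_i$ and with all angular components equal to $1$. Put
$$G'=v^{-1}(O(a)^r)/\langle q_1,\dots,q_r\rangle.$$
This is an $r$-dimensional definable group: use the preimage of a fundamental domain for $\Pi'$. It is an extension of $\Pi'$ by $(\mathcal O^\times)^r$. The angular components descend to $G'$, and $(1+I)^r\subseteq G'^{00}$ by Lemma 6.1. Hence
$$G'/G'^{00}\cong(\mathcal O_F^\times)^r\times\Pi'/\Pi'^{00}.$$
The $n$-dimensional group $G'\times K^{n-r}$ therefore realizes $C$.

**(4)** By (2), $G/G^{00}$ is profinite exactly when $r=0$. By Fact 6.5 and Lemma 6.6, this is equivalent to the stated condition on $\Pi$.

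Suppose the original group is defined over $F$. Then so is $N$, being canonical. By Fact 6.5, $\Pi$ contains a copy of $\Gamma^{s-r}$ with a bounded set of coset representatives. The existence of $U$, of its standard subgroup, of the isomorphism $G/U\cong\Pi$ and of this copy is a first-order condition on the parameters in the formulas used. So such data exist over $\mathcal F$.

A bounded Presburger set defined over $\mathbb Z$ is finite. For these data, therefore, both $U/U^{00}$ and $\Pi/\Pi^{00}$ are profinite. Hence so is $G/G^{00}$. ∎

## 8. Proof of Theorem D

Now work in the pure field $F=\mathbb Q_p$. Definable groups are $p$-adic Lie groups [Pi], and a definable set has the same dimension as its Zariski closure.

Call $G$ *almost algebraic* if a finite-index definable subgroup has a definable homomorphism with finite kernel to some $\mathbf H(F)$. By taking Zariski closures, we may always arrange that $\mathbf H$ is connected and the image is open. We use two known results.

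- Definably amenable groups are almost algebraic [JY, Theorem 1.4].
- For any $G$, there is a definable isomorphism $\iota$ from an open subgroup $G_0\le G$ onto an open subgroup of $\mathbf H(F)$, for some connected algebraic group $\mathbf H$ [HP].

**Lemma 8.1.** Let $G=DQ$, where $D$ and $Q$ are almost algebraic definable subgroups and $D$ is normal. Then $G$ is almost algebraic.

*Proof.* Take $\iota:G_0\to\mathbf H(F)$ as above. Let $\Delta\subseteq\mathfrak g\oplus\mathrm{Lie}\,\mathbf H$ be the graph of $d\iota$. Let $E\le G\times\mathbf H(F)$ be the stabilizer of $\Delta$ under the adjoint action. Then $E$ contains the graph of $\iota$. The kernel of $E\to G$ is $Y=Z(\mathbf H)(F)$, which is central in $E$.

A *lift* of a definable subgroup $A\le G$ is a definable subgroup of $E$ that has Lie algebra contained in $\Delta$ and projects onto a finite-index subgroup of $A$.

*Every almost algebraic $A$ has a lift.* Let $\alpha:A_1\to\mathbf A(F)$ have finite kernel and open image, where $A_1$ has finite index in $A$ and $\mathbf A$ is a connected algebraic group. Let $\mathbf A'\le\mathbf A\times\mathbf H$ be the identity component of the Zariski closure of
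$$\{(\alpha(x),\iota(x)):x\in A_1\cap G_0\}.$$
It has dimension $\dim A$, so $\mathbf A'\to\mathbf A$ is an isogeny. By finiteness of Galois cohomology, the image of $\mathbf A'(F)$ has finite index in $\mathbf A(F)$. Hence
$$\widetilde A=\{(x,h)\in A_1\times\mathbf H(F):(\alpha(x),h)\in\mathbf A'(F)\}$$
projects with finite kernel onto a finite-index subgroup of $A$.

An open subgroup of $\widetilde A$ lies in the graph of $\iota$. So $\mathrm{Lie}\,\widetilde A\subseteq\Delta$, and the $\widetilde A$-orbit of $\Delta$ in the Grassmannian has dimension $0$. This orbit is definable, hence finite. Thus $\widetilde A\cap E$ is a lift.

*The subgroup $D$ has a lift that is normal in $E$.* Let $\widetilde D$ be a lift and $e\in E$. Then the conjugate $\widetilde D^e$ is also a lift of $D$. The homomorphism
$$\widetilde D\times_G\widetilde D^e\to Y,\qquad(x,x')\mapsto xx'^{-1},$$
has zero derivative, because $\Delta\to\mathfrak g$ is injective. So its image is finite, of size bounded independently of $e$ by uniform finiteness. Hence $\widetilde D\cap\widetilde D^e$ has bounded finite index in $\widetilde D$. By Baldwin–Saxl, $\bigcap_e\widetilde D^e$ has finite index in $\widetilde D$. Replace $\widetilde D$ by this intersection.

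Now let $\widetilde Q$ be a lift of $Q$. Then $\widetilde G=\widetilde D\widetilde Q$ is a definable group with Lie algebra $\mathrm{Lie}\,\widetilde D+\mathrm{Lie}\,\widetilde Q\subseteq\Delta$. So it is a lift of $G$, and both of its projections have finite kernel. In particular $\Phi=\widetilde G\cap Y$ is a finite central subgroup of $\mathbf H$. The group $\widetilde G$ thus defines a homomorphism with finite kernel from a finite-index subgroup of $G$ to $(\mathbf H/\Phi)(F)$. ∎

**Proof of Theorem D.** Use induction on $\dim G$. Let $\mathfrak r$ be the solvable radical of $\mathfrak g$. After passing to finite index, $\ker\mathrm{Ad}=Z(G)$ and $G$ preserves each simple factor of $\mathfrak g/\mathfrak r$. Each factor is an irreducible $G$-module.

Suppose first that the image of $G$ in $\mathrm{Aut}(\mathfrak g/\mathfrak r)$ is compact. The kernel $R$ has Lie algebra $\mathfrak r$. So the Zariski closure of $\mathrm{Ad}(R)$ has solvable identity component, and $R$ is virtually solvable. Thus $G$ is amenable as a locally compact group. An invariant mean on $L^\infty(G)$ restricts to an invariant finitely additive probability measure on definable sets. So $G$ is definably amenable, and [JY] applies.

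Otherwise, by (T), some $g\in G$ has an eigenvalue of absolute value $<1$ on a simple factor $\bar{\mathfrak s}$. The semisimple part of $\mathrm{Ad}\,g$ is a semisimple automorphism of $\mathfrak g$, so it preserves some Levi subalgebra [Mo]. Let $\mathfrak s$ be the factor of that Levi subalgebra lying over $\bar{\mathfrak s}$. It contains some $X\ne0$ with $(\mathrm{Ad}\,g)^kX\to0$.

Let $\rho:\mathbf S\to\mathrm{GL}(\mathfrak g)$ integrate $\mathrm{ad}|_{\mathfrak s}$, with $\mathbf S$ simply connected. The subgroup $\rho^{-1}(\mathrm{Ad}\,G)$ of $\mathbf S(F)$ is open, and it is noncompact by (E). So it equals $\mathbf S(F)$ by (S1).

Lemma 5.2 now gives a definable subgroup $Q\le G$ that $\mathrm{Ad}$ maps onto $\rho(\mathbf S(F))$ with finite kernel. In particular $Q$ is almost algebraic. Let $D$ be the kernel of $G\to\mathrm{Aut}(\bar{\mathfrak s})$. It has smaller dimension than $G$, so it is almost algebraic by induction. By (S4), $DQ$ has finite index in $G$. Lemma 8.1 finishes the proof. ∎
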